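\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title{The cube-root threshold for cliques in generalized Paley graphs over extension fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q=p^n$, where $n$ is fixed and $p$ is a large prime. We show that if a nontrivial multiplicative character of $\F_Q$ is constant on $A-B$ and $|A|,|B|\ge Q^{1/3+\varepsilon}$, then $Q$ is a square and all but $O(\log Q)$ points of $A\cup B$ lie on one Baer subline. The exponent $1/3$ is optimal whenever $3\mid n$. Consequently, the clique number of a generalized Paley graph on $\F_Q$ either equals $\sqrt Q$ or is at most $Q^{1/3+o(1)}$, and the cubic Paley graph of order $p^3$ has clique number $p^{1+o(1)}$. We also confirm the case $d=2$ of a conjecture of Martin and Yip on maximal cliques along prime powers of bounded exponent, and we show that the case $d=3$ is false as stated.
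\end{abstract}

\maketitle

\section{Introduction}

In this paper $p$ is a prime, $Q=p^n$, and $\F_Q$ is the field with $Q$ elements. Multiplicative characters are extended by $\chi(0)=0$.

Let $\chi$ be a nontrivial multiplicative character of $\F_Q$. If $\chi$ is constant on the difference set $A-B$, then orthogonality gives $|A||B|\le Q$. This is sharp when $Q=q^2$ and $\chi$ is trivial on $\F_q^*$, as one sees from $A=B=\F_q$. In all other cases one expects $\min\{|A|,|B|\}$ to be far smaller than $\sqrt Q$. Over prime fields, Hanson and Petridis \cite{HP21} improved the bound by a constant factor, and Cochrane \cite{C26} has very recently obtained the first power saving, namely $\min\{|A|,|B|\}=O(p^{2/5})$.

Our main result lowers the exponent to $1/3$ over extensions of every fixed degree and identifies the exceptions. A \emph{Baer subline} of $\PP^1(\F_{q^2})=\F_{q^2}\cup\{\infty\}$ is an image of $\PP^1(\F_q)$ under $\mathrm{PGL}_2(\F_{q^2})$.

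\begin{thm}\label{thm:main}
Let $n\ge1$ and $\varepsilon>0$, and let $p$ be sufficiently large in terms of $n$ and $\varepsilon$. Let $\chi$ be a multiplicative character of $\F_Q$ of order $d\ge2$. Suppose that $A,B\subset\F_Q$ satisfy
$$|A|,|B|\ge Q^{1/3+\varepsilon},$$
and that $\chi(a-b)$ has the same value for all $a\in A$ and $b\in B$ with $a\ne b$. Then $Q=q^2$ is a square, $d\mid(q+1)$, and some Baer subline contains all but at most $4\lceil\log_2q\rceil$ points of $A\cup B$.
\end{thm}

\noindent
The exponent cannot be lowered if $3\mid n$. Indeed, when $p\equiv1\pmod 3$, a cubic character of $\F_Q$ is trivial on the nonzero elements of the subfield of order $Q^{1/3}$, while no power of $p$ is $-1$ modulo $3$.

We turn to the applications. For $d\ge2$ and $Q\equiv1\pmod{2d}$, the \emph{generalized Paley graph} $GP(Q,d)$ has vertex set $\F_Q$, and its edges are the pairs whose difference is a nonzero $d$-th power. The case $d=2$ gives the Paley graph. We write $\omega$ for the clique number. If $Q=q^2$ and $d\mid(q+1)$, then $\omega(GP(Q,d))=q$, and the maximum cliques were classified by Blokhuis \cite{B84} and Sziklai \cite{S99}. In the remaining cases, with $d$ fixed and $n\ge2$, the earlier bounds that we know of improve on $\sqrt Q$ by at most a constant factor; see Yip \cite{Y22,Y23}. Theorem~\ref{thm:main} with $A=B$ immediately gives the following gap.

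\begin{thm}\label{thm:clique}
Let $n\ge1$ and $\varepsilon>0$, and let $p$ be sufficiently large in terms of $n$ and $\varepsilon$. Unless $n$ is even and $d\mid(p^{n/2}+1)$, we have
$$\omega\big(GP(p^n,d)\big)\le p^{n/3+\varepsilon}.$$
In particular, as $p\to\infty$ through primes $p\equiv1\pmod 3$,
$$\omega\big(GP(p^3,3)\big)=p^{1+o(1)}.$$
\end{thm}

The lower bound in the last statement comes from the clique $\F_p$. More generally, $\F_q$ is believed to be a maximum clique of $GP(q^d,d)$ when $q\equiv1\pmod d$; see Martin and Yip \cite[Remark~6.3]{MY}. For prime $q$, Theorem~\ref{thm:clique} confirms the predicted exponent when $d=3$, and replaces the exponent $d/2$ by $d/3$ for every $d\ge3$.

Martin and Yip constructed maximal cliques of size about $q/m$ in $GP(q^d,d)$ for each $m$ whose prime factors all divide $d$. They conjectured \cite[Conjecture~6.4]{MY} that these numbers $1/m$, together with $0$, are the only limit points of $|C|/q$ for maximal cliques $C$. They made a parallel conjecture for $GP(q^2,d)$ with $d\mid(q+1)$, with limit points $0,1,1/d,1/d^2,\ldots$. For $d=2$ the two statements coincide, and they extend an asymptotic form of a conjecture of Baker, Ebert, Hemmeter, and Woldar \cite{BEHW96}. Our next result excludes all other limit points for $GP(q^2,d)$ when $q$ runs over prime powers of bounded exponent, and it applies well below linear size.

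\begin{thm}\label{thm:spectrum}
Let $f\ge1$ and $\varepsilon>0$, let $q=p^f$ with $p$ sufficiently large in terms of $f$ and $\varepsilon$, and let $d\ge2$ divide $q+1$. If $C$ is a maximal clique of $GP(q^2,d)$ with $|C|\ge q^{2/3+\varepsilon}$, then
$$|C|=\frac q{d^s}+O(\sqrt q\log q)$$
for some integer $s\ge0$.
\end{thm}

For $d=3$, the exceptional case of Theorem~\ref{thm:main} does occur among the graphs $GP(q^3,3)$, and it makes a restriction on $q$ necessary.

\begin{prop}\label{prop:false}
Let $q$ run over the squares of odd primes $p\equiv2\pmod3$. Then every positive real number is a limit point of $|C|/q$, where $C$ is a maximal clique of $GP(q^3,3)$. Hence \cite[Conjecture~6.4]{MY} is false for $d=3$.
\end{prop}

Our starting point is Cochrane's form of Stepanov's method \cite{C26}. He works with functions on $B\times B$ and multiplies them by polynomials of low degree, after which a recurrence shows that high derivatives span an unexpectedly small space. We use this idea, and his analysis of a relation at its singular points, with many copies of $B$. In an extension field we treat $x,x^p,\ldots,x^{p^{n-1}}$ as independent coordinates. The new difficulty is that $A$ and $B$ become subsets of $n$-space that may lie on varieties of any dimension and degree. We deal with this by moving $B$ to a curve and by choosing the orders of differentiation according to the geometry of $A$.

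Here is the plan of the paper. Section~\ref{sec2} finds the curve, and Section~\ref{sec3} chooses the orders of differentiation. Section~\ref{sec4} proves the necessary linear independence of derivatives. We prove Theorem~\ref{thm:main} in Section~\ref{sec5}, and Theorem~\ref{thm:spectrum} and Proposition~\ref{prop:false} in Section~\ref{sec6}. Section~\ref{sec7} describes what remains open.

\section{Curves through many points}\label{sec2}

Until the end of Section~\ref{sec5}, implied constants depend only on $n$ and $\varepsilon$, and $p$ is sufficiently large. We may assume that $\varepsilon\le1/10$. Let $\K$ be an algebraic closure of $\F_p$. We identify $x\in\F_Q$ with the point
$$(x_0,\ldots,x_{n-1})\in\K^n,\qquad x_i=x^{p^i},$$
and read subscripts of coordinates modulo $n$. Each coordinate is injective on $\F_Q$. The bijection
$$\phi(x_0,\ldots,x_{n-1})=(x_{n-1}^p,x_0^p,\ldots,x_{n-2}^p)$$
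of $\K^n$ fixes $\F_Q$ pointwise. It is an automorphism of $\K$ followed by a permutation of the coordinates, so transporting polynomials or curves by $\phi$ preserves degrees and orders of vanishing.

\begin{lem}\label{lem:digits}
For each nontrivial character $\chi$ of $\F_Q$ there are integers $t_i\in[\frac p{5n},p-\frac p{5n}]$ such that $\prod_{i=0}^{n-1}x_i^{t_i}=1$ whenever $\chi(x)=1$.
\end{lem}

\begin{proof}
Let $d$ be the order of $\chi$. For $0<m<d$, the base-$p$ digits of $m(Q-1)/d$ are the numbers $\lfloor p\{mp^j/d\}\rfloor$ with $0\le j<n$. For each $j$, fewer than $d/(2n)$ values of $m$ put $mp^j/d$ at distance less than $1/(4n)$ from an integer. Since $d/2\le d-1$, some $m$ avoids this for every $j$. Take the digits of the corresponding exponent.
\end{proof}

For an irreducible curve $\Gamma\subset\K^n$, we regard the $x_i$ as rational functions on its smooth projective model. Let $D(\Gamma)$ be the largest of their degrees and let $G_\Gamma$ be the sum of their polar divisors. Thus $D(\Gamma)\le\deg\Gamma$ and $\deg G_\Gamma\le nD(\Gamma)$. To evaluate functions at a point of $\Gamma$, we fix one point of the model above it.

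We need a theorem of Chardin and Philippon \cite[Corollaire~3]{CP99}: if $X\subset\K^n$ is a union of $r$-dimensional irreducible components of a set defined by polynomials of degree at most $\delta$, then the polynomials of degree at most $n\delta+m$ restrict to a space of dimension at least
\begin{equation}\label{eq:CP}
\deg X\cdot\binom{m+r}r
\end{equation}
on $X$. The next lemma is a degree reduction argument of the kind developed by Walsh \cite{W20}.

\begin{lem}\label{lem:curve}
There is $c_0=c_0(n)\in(0,1]$ such that every nonempty finite set $B\subset\K^n$ satisfies $|B\cap\Gamma|\ge c_0|B|^{1/n}\deg\Gamma$ for some irreducible curve $\Gamma$.
\end{lem}

\begin{proof}
Put $m=\lfloor|B|^{1/n}\rfloor$. Choose a minimal subset $B'\subset B$ that lies in an irreducible variety $W$ of positive dimension with $|B'|\ge m^{\dim W}\deg W$. Such a subset exists, because $B\subset\K^n$ qualifies. By minimality, every irreducible $W'$ of positive dimension contains at most $m^{\dim W'}\deg W'$ points of $B'$.

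Let $V(\delta)$ be the common zero set of the polynomials of degree at most $\delta$ that vanish on $B'$. Set $\delta_n=m$ and $\delta_{r-1}=n\delta_r+2n^2m$. For $1\le r\le n$, let $X_r$ be the union of those $r$-dimensional components of $V(\delta_r)$ that lie in $V(\delta_{r-1})$. The restriction to $X_r$ of a polynomial of degree at most $\delta_{r-1}$ is determined by its values on $B'$. Hence \eqref{eq:CP} gives $2nm^r\deg X_r\le|B'|$, and so $|B'\cap X_r|\le|B'|/(2n)$. At least half of the points of $B'$ therefore lie on no $X_r$. By descending induction, $V(\delta_r)$ has dimension at most $r$ at each of them, so they are isolated in $V(\delta_0)$.

Cut $W$ successively by $\dim W-1$ general polynomials of degree at most $\delta_0$ vanishing on $B'$, each time keeping only the components through these isolated points. We obtain a curve of degree at most $\delta_0^{\dim W-1}\deg W\ll|B'|/m$ that contains half of $B'$. One of its components is as required.
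\end{proof}

We now fix the parameters
\begin{equation}\label{eq:par}
N=\lfloor Q^{1/3+\varepsilon}/4\rfloor,\qquad \sigma=c_0N^{1/n},\qquad k=\lceil p^{\varepsilon/2}\rceil,\qquad l_0=n(\lceil2/\varepsilon\rceil+2),
\end{equation}
so that $k^3\le\sigma\le p$. Call an irreducible curve $\Gamma$ \emph{rich} for $B\subset\F_Q$ if $|B\cap\Gamma|\ge\sigma D(\Gamma)$ and $x_0$ has degree $D(\Gamma)$ on $\Gamma$. Applying a power of $\phi$ to the curve in Lemma~\ref{lem:curve}, we see that every $B\subset\F_Q$ with $|B|\ge N$ has a rich curve. All coordinates are nonconstant on a rich curve.

\section{Interpolation with derivatives}\label{sec3}

We write $\partial^{[\br]}$ for Hasse derivatives, and $\br<\bJ$ means that $0\le r_i<J_i$ for all $i$. In the next proposition, the second alternative says that a box of derivatives at the points of $A$ determines a polynomial, using only slightly more conditions than there are coefficients. The thresholds in the proof are related to the successive minima of Ambro and Ito \cite{AI20}.

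\begin{prop}\label{prop:interp}
Let $A\subset\K^n$ be finite and nonempty, and let $M\ge2$ and $J\ge1$ be integers. At least one of the following holds.
\begin{enumerate}
\item[(a)] There is an irreducible curve $\Gamma$ meeting $A$ such that every polynomial of degree at most $M$ that vanishes to order at least $J$ at all points of $A$ vanishes on $\Gamma$.
\item[(b)] There are integers $J_0,\ldots,J_{n-1}$ with $J\le J_i\ll M$ and
$$J_0\cdots J_{n-1}\ll(M\log M)^n/|A|$$
such that no nonzero polynomial $P$ of degree at most $M$ satisfies $\partial^{[\br]}P(a)=0$ for all $a\in A$ and all $\br<\bJ$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct sets $A=A_0\supset\cdots\supset A_n$, an ordering $i_1,\ldots,i_n$ of the coordinates, and powers of two $\lambda_1,\ldots,\lambda_n$. Put $I_j=\{i_1,\ldots,i_j\}$. To each $a\in A_j$ we attach an algebraically closed field $F_j\supset\K$ and a point $y_j\in F_j^n$ whose coordinates in $I_j$ are algebraically independent over $\K$. We start with $F_0=\K$ and $y_0=a$. Let $S_j\subset F_j^n$ be the affine subspace through $y_j$ on which the coordinates in $I_j$ are constant, and let $\ord_{j,a}P$ be the order of $P|_{S_j}$ at $y_j$.

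Given the data at stage $j-1$, define
$$\Sigma_j(\lambda)=\{P\in\K[x_0,\ldots,x_{n-1}]:\deg P\le M,\ \ord_{j-1,a}P\ge\lambda\text{ for all }a\in A_{j-1}\}.$$
For each $a\in A_{j-1}$, take the least $\lambda\in\{1,2,4,\ldots\}$ such that all members of $\Sigma_j(\lambda)$ vanish on some irreducible curve $C\subset S_{j-1}$ through $y_{j-1}$. Any $\lambda>M$ has this property, so $\lambda\le2M$. Choose $i\notin I_{j-1}$ with $dx_i\ne0$ on $C$. Let $F_j$ be an algebraic closure of $F_{j-1}(C)$, and let $y_j$ be the generic point of $C$. By the pigeonhole principle, $(\lambda,i)$ takes a single value $(\lambda_j,i_j)$ on a subset $A_j$ of size $\gg|A_{j-1}|/\log M$.

If $\lambda_1\le J$, then (a) holds. Assume that $\lambda_1>J$, and put
$$\lambda_j^*=\max\{\lambda_1,\ldots,\lambda_j\},\qquad J_{i_j}=(n+1)\lambda_j^*.$$
Suppose that $P$ satisfies the vanishing conditions in (b). We claim that $\partial^{[\br]}P(y_j)=0$ for every $a\in A_j$, provided that $\br$ is supported outside $I_j$ and $r_{i_s}<(n+1-j)\lambda_s^*$ for all $s>j$. For $j=0$ this is the hypothesis. If it holds for $j-1$, then every derivative allowed at stage $j$ belongs to $\Sigma_j(\lambda_j)$, since $\lambda_j\le\lambda_s^*$ for $s\ge j$. Such a derivative vanishes on $C$ and hence at $y_j$, which proves the claim. In particular $P(y_n)=0$, so $P=0$.

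It remains to bound $\prod_j\lambda_j^*$. Let $a\in A_n$. For an irreducible variety $W\subset\K^n$, let $\mult_{j,a}W$ be the Hilbert--Samuel multiplicity of the scheme $W_{F_j}\cap S_j$ at $y_j$, or zero if $y_j\notin W$. Extend this definition linearly to cycles. The map from $S_j$ to affine space over $\K$ is flat, being a localization followed by a field extension. Thus the scheme above, if nonempty, has pure dimension $\dim W-j$. If $\dim W>j$ and $P$ does not vanish on $W$, then \cite[Theorem~14.9]{M86} gives
\begin{equation}\label{eq:m1}
\mult_{j,a}\big(\operatorname{div}(P|_W)\big)\ge\ord_{j,a}P\cdot\mult_{j,a}W.
\end{equation}
We also have
\begin{equation}\label{eq:m2}
\mult_{j-1,a}W\ge\mult_{j,a}W.
\end{equation}
Indeed, if $y_j\in W$, then $W_{F_{j-1}}\cap S_{j-1}$ contains $C$, and by semicontinuity its multiplicity at $y_{j-1}$ is at least its multiplicity along $C$. The latter equals $\mult_{j,a}W$. This is because $F_{j-1}(C)$ is separable over $F_{j-1}(x_{i_j})$, so that extending scalars from $F_{j-1}(x_{i_j})$ to $F_j$ gives a flat map of local rings under which the maximal ideal generates the maximal ideal.

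Let $\iota(j)$ be the least index with $\lambda_{\iota(j)}=\lambda_j^*$. Then $\iota$ is nondecreasing and $\iota(j)\le j$. Starting with $Z_n=\K^n$, we construct effective cycles $Z_j$ of dimension $j$. Given $Z_j$, discard the components that contain none of the points $y_{\iota(j)-1}$ attached to $a\in A_n$. Each remaining component contains a curve through such a point inside the corresponding subspace $S_{\iota(j)-1}$. By the minimality of $\lambda_{\iota(j)}\ge2$, a general $P\in\Sigma_{\iota(j)}(\lambda_j^*/2)$ vanishes on none of these components. Let $Z_{j-1}$ be the divisor of $P$ on the remaining cycle. Inequalities \eqref{eq:m1} and \eqref{eq:m2} show that $Z_0$ has multiplicity at least $\prod_j(\lambda_j^*/2)$ at each $a\in A_n$. B\'ezout's theorem gives $\deg Z_0\le M^n$, and (b) follows.
\end{proof}

\section{Independence of derivatives on a grid}\label{sec4}

In this section $B\subset\F_Q$ has at least $N$ elements, $\Gamma$ is a rich curve for $B$, and $D=D(\Gamma)$. The curve $\Gamma_i=\phi^i(\Gamma)$ contains the same points of $B$, and $x_i$ has degree $D$ on it. Write $G_i=G_{\Gamma_i}$. The dimension of the Riemann--Roch space $L(mG_i)$ is independent of $i$, and for $0\le m\le3\sigma/k^2$ it lies between $1$ and $mnD+1\le Q$. The interval $[\sigma/k^3,\sigma/k^2]$ contains $\gg\log p$ powers of $3$. It therefore contains an integer $e$ such that
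\begin{equation}\label{eq:doubling}
\dim L(3eG_i)\ll\dim L(eG_i).
\end{equation}

Fix disjoint subsets $B_1,\ldots,B_{l_0}$ of $B\cap\Gamma$, each of size $\gg\sigma D\ge k^2eD$. A \emph{grid} is a product $\Omega=B_1\times\cdots\times B_l$ with $l\le l_0$, in which each factor $B_j$ is regarded as a subset of a specified curve $\Gamma_{i(j)}$. Put
$$E_\Omega=\bigotimes_{j=1}^lL(eG_{i(j)}),\qquad E_\Omega^+=\bigotimes_{j=1}^lL(3eG_{i(j)}).$$
These are spaces of functions on $\Omega$, since $|B_j|>3neD$. Fix integers $\theta_i\in[\frac p{6n},p-\frac p{6n}]$. For $\omega=(u^{(1)},\ldots,u^{(l)})\in\Omega$ and $\bT=(T_0,\ldots,T_{n-1})$, define
\begin{equation}\label{eq:f}
h_i(Y)=\prod_{j=1}^l\big(Y-u^{(j)}_i\big),\qquad f(\bT,\omega)=\prod_{i=0}^{n-1}h_i(T_i)^{\theta_i}.
\end{equation}
Let $H_\Omega\subset\K^\Omega$ be the span of the functions $f(y,\cdot)$ with $y\in\K^n$. The product of two spaces of functions means the span of the pointwise products.

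\begin{prop}\label{prop:lower}
There is a grid $\Omega$ such that $\dim(H_\Omega E_\Omega)\gg(p/e)^n\dim E_\Omega$.
\end{prop}

For a subspace $U\subset E_\Omega$ and integers $1\le J_i<p$, call $(\Omega,U,\bJ)$ \emph{free} if there is no nontrivial relation
\begin{equation}\label{eq:relation}
\sum_{\br<\bJ}c_\br(\bT,\omega)\,\partial^\br f(\bT,\omega)=0\quad\text{for all }\omega\in\Omega,\qquad c_\br\in U\otimes\K(\bT).
\end{equation}
Here $\partial^\br$ is an ordinary derivative in $\bT$. We first find a free triple with small $\bJ$, and then enlarge $\bJ$ by adding factors to the grid. We write $(y)_r=y(y-1)\cdots(y-r+1)$.

\begin{lem}\label{lem:base}
There is a free triple $(\Omega,U,\bJ)$ with $n$ factors such that $\dim U\ge(ne+1)^{-n}\dim E_\Omega$ and $J_i=e\lfloor\sqrt k\rfloor$ for all $i$.
\end{lem}

\begin{proof}
Use one factor on each of $\Gamma_0,\ldots,\Gamma_{n-1}$. The direct image of $\mathcal O(eG_i)$ under $x_i\colon\Gamma_i\to\PP^1$ is a direct sum of line bundles $\mathcal O(a)$, where $aD\le\deg(eG_i)\le neD$. Choose a nonzero section of each summand with $a\ge0$. These sections are linearly independent over $\K(x_i)$, and there are at least $\dim L(eG_i)/(ne+1)$ of them. Let $U$ be the tensor product of their spans.

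Suppose that \eqref{eq:relation} holds with $c_\br\in U\otimes\K[\bT]$. After multiplication by $f^{-1}\prod_ih_i(T_i)^{J_i}$, its left side has polar degree $O(\sqrt k\,eD)$ on each curve. This is less than $|B_j|$, so the relation holds over the function field $L$ of $\Gamma_0\times\cdots\times\Gamma_{n-1}$.

Let $v_i\in L$ be the function $x_i$ on the factor $\Gamma_i$, and put $z_i=T_i-v_i$. The $v_i$ are algebraically independent, and a basis of $U$ is linearly independent over $\K(v_0,\ldots,v_{n-1})$. Hence each nonzero $c_\br$ is a unit of $L[[z_0,\ldots,z_{n-1}]]$. Since $(\theta_i)_{r_i}\ne0$, the quotient $\partial^\br f/f$ is a unit times $\prod_iz_i^{-r_i}$. A term with $c_\br\ne0$ and $\sum_ir_i$ maximal therefore cannot cancel.
\end{proof}

The next lemma is a simple relative of Dyson's lemma \cite{D47}.

\begin{lem}\label{lem:dyson}
Let $K\supset\K$ be a field, and let $c\in L(eG_i)\otimes K[T]$ be nonzero of degree at most $\Delta$ in $T$, where $1\le\Delta<p$. If $\mu\ge2ne$, then there are at most $neD(1+8\Delta/\mu)$ points $u\in B\cap\Gamma_i$ such that $c(T,u)$ vanishes to order at least $\mu$ at $T=u_i$.
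\end{lem}

\begin{proof}
We may assume that $K$ is algebraically closed. View $c$ as a section of $\mathcal O(\Delta)\boxtimes\mathcal O(eG_i)$ on the product of $\PP^1$ and the smooth model of $\Gamma_i$. Write its divisor as $\sum_jm_jZ_j$, where the irreducible curve $Z_j$ is cut out by a binary form of degree $a_j$ with coefficients in a line bundle of degree $b_j\ge0$. Then $\sum m_ja_j=\Delta$ and $\sum m_jb_j\le neD$.

The components with $a_j=0$ are fibers over at most $neD$ points $u$, and we set those points aside. For the other $u$, let $I_j(u)$ be the multiplicity of $u_i$ as a root of the $j$-th form. Since $a_j<p$, the discriminant of that form is nonzero. It has at most $2a_jb_j$ zeros and vanishes at $u$ to order at least $I_j(u)-1$. If $Z_j$ is not the graph of $x_i$, then it meets that graph in at most $a_jD+b_j$ points, and so
$$\sum_uI_j(u)\le2a_jb_j+a_jD+b_j.$$
The graph itself has $(a_j,b_j)=(1,D)$, so it contributes at most $ne\le\mu/2$ to the order of vanishing at each $u$. The remaining components contribute at most $2\Delta neD+\Delta D+neD\le4\Delta neD$ in total. The bound follows.
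\end{proof}

Put $c_1=1/(2^{n+7}l_0)$.

\begin{lem}\label{lem:step}
Let $(\Omega,U,\bJ)$ be free, with $l<l_0$ factors, and suppose that $32ne\le J_i\le c_1p$ for some $i$. Let $\bJ'$ be obtained from $\bJ$ by replacing $J_i$ with $\min\{kJ_i,\lfloor c_1p\rfloor\}$. Let $\Omega'=\Omega\times B_{l+1}$, with the new factor on $\Gamma_i$. Then there is a subspace $U''$ of $U'=U\otimes L(eG_i)$ with $\dim U''\ge\frac12\dim U'$ such that $(\Omega',U'',\lceil\bJ'/2\rceil)$ is free.
\end{lem}

\begin{proof}
Write $T,J,J',\theta$ for $T_i,J_i,J'_i,\theta_i$, and let $K$ be the field generated over $\K$ by the other variables. Factor $f(\bT,\omega)=f_\omega(T)f^*_\omega$, where $f_\omega=h_i(T)^\theta$ and $f_\omega^*\in K$. Let $V$ be the $K$-space of families $w=(w_{\mathbf s})$ in $U\otimes K$, indexed by $\mathbf s<\bJ$ with $s_i=0$. Put
$$\langle w,\omega\rangle=\sum_{\mathbf s}w_{\mathbf s}(\omega)\,\partial^{\mathbf s}f_\omega^*,\qquad \nu=\dim V,\qquad\nu'=\nu\dim L(eG_i),\qquad\mu=\lfloor J/8\rfloor.$$
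By the Leibniz rule, a relation \eqref{eq:relation} for $(\Omega',U',\bJ')$ takes the form
\begin{equation}\label{eq:newrel}
\sum_{r<J'}\big\langle \alpha_uc_r(T,u),\omega\big\rangle\,\partial^r\big((T-u_i)^\theta f_\omega(T)\big)=0\qquad(u\in B_{l+1},\ \omega\in\Omega).
\end{equation}
Here $c_r\in V\otimes_\K L(eG_i)\otimes_K K(T)$, and $\alpha_u$ is an invertible triangular map of $V$ that does not involve $T$.

\smallskip
\emph{Step 1: specializing $T$.}
For $u\in B_{l+1}$, put $z=T-u_i$ and $f_\omega=\sum_sg_{s,\omega}z^s$, and define
$$\mathcal K_u=\Big\{(w_s)\in V^{4\mu}:\sum_{s<4\mu}\langle w_s,\omega\rangle g_{s,\omega}=0\text{ for all }\omega\in\Omega\Big\}.$$
We claim that
\begin{equation}\label{eq:kernels}
\sum_{u\in B_{l+1}}\dim\mathcal K_u\le2l_0\nu J.
\end{equation}
This is a Wronskian count, as in \cite{GK16}. Consider the $V^*$-valued polynomials $\Phi_\omega=\langle\cdot,\omega\rangle f_\omega$. By freeness, we can choose $\nu J$ of them for which the square matrix with rows $(\Phi_\omega,\partial\Phi_\omega,\ldots,\partial^{J-1}\Phi_\omega)$ is nonsingular. Multiplying each row by its $h_i^J/f_\omega$ makes the determinant a nonzero polynomial of degree at most $l_0\nu J^2$. These multipliers are units at $T=u_i$, because the sets $B_j$ are disjoint.

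The span of the chosen $\Phi_\omega$ has a basis adapted to the filtration by order of vanishing at $z=0$. Let $o_1,\ldots,o_{\nu J}$ be the orders. At most $\nu j$ of them are less than $j$, and at most $\nu j-\dim\mathcal K_u$ of them are if $j\ge4\mu$. Hence the determinant vanishes at $z=0$ to order at least
$$\sum_bo_b-\nu\binom J2\ge(J-4\mu+1)\dim\mathcal K_u\ge\frac J2\dim\mathcal K_u.$$
The values $u_i$ are distinct, so \eqref{eq:kernels} follows.

\smallskip
\emph{Step 2: relations of low degree.}
Put $\Delta=2^{n+6}l_0J'<p$. For $j\le J'$, let $\mathcal R_j$ be the $K$-space of solutions of \eqref{eq:newrel} in which each $c_r$ is a polynomial in $T$ of degree less than $\Delta$ and $c_r=0$ for $r\ge j$. Given an element of $\mathcal R_j$ and a point $u\in B_{l+1}$, expand $\alpha_uc_r(T,u)=\sum_ac_{r,a}z^a$ with $c_{r,a}\in V$, and set
$$\Lambda_b(y)=\sum_{\substack{0\le r<j,\ a\ge0\\a+j-1-r=b}}c_{r,a}\,(y)_r.$$
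The coefficient of $z^{\theta-j+1+m}$ in \eqref{eq:newrel} is $\sum_{s\le m}\langle\Lambda_{m-s}(\theta+s),\omega\rangle g_{s,\omega}$. For each $m<4\mu$, the tuple $(\Lambda_{m-s}(\theta+s))_{s\le m}$, padded with zeros, therefore belongs to $\mathcal K_u$. This defines a linear map
\begin{equation}\label{eq:window}
\mathcal R_j\longrightarrow\bigoplus_{u\in B_{l+1}}\mathcal K_u^{\,4\mu}.
\end{equation}

Take an element of its kernel, and let $b<2\mu$. Then $\Lambda_b(\theta+s)=0$ for $0\le s<2\mu$. On the other hand, $\Lambda_b$ is $(y)_{r_0}$ times a polynomial of degree at most $b$, where $r_0=\max\{0,j-1-b\}$. We have $(\theta+s)_{r_0}\ne0$, since $r_0\le\theta$ and $\theta+s<p$. Thus $\Lambda_b=0$, so $c_{r,a}=0$ whenever $a+j-1-r<2\mu$. In particular, if $r\ge j-\mu$, then $c_r(T,u)$ vanishes to order at least $\mu$ at $T=u_i$ for every $u\in B_{l+1}$. Since $\Delta/\mu\ll k$ and $|B_{l+1}|\gg k^2eD$, Lemma~\ref{lem:dyson}, applied to each coordinate of $c_r$, gives $c_r=0$.

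The kernel of \eqref{eq:window} is therefore contained in $\mathcal R_{j-\mu}$. Applying this at most $2J'/\mu$ times and using \eqref{eq:kernels}, we get
\begin{equation}\label{eq:few}
\dim\mathcal R_{J'}\le16l_0\nu JJ'.
\end{equation}

\smallskip
\emph{Step 3: arbitrary relations.}
Let $\rho$ be the dimension over $K(T)$ of the space of all solutions of \eqref{eq:newrel}. The system has $\nu'J'$ unknowns and is equivalent to $\nu'J'-\rho$ of its equations. Normalizing as in Step~1, we may take the coefficients to be polynomials of degree at most $l_0J'$. Counting linear conditions over $K$ gives
$$\dim\mathcal R_{J'}\ge\nu'J'\Delta-(\nu'J'-\rho)(\Delta+l_0J')\ge\rho\Delta-l_0\nu'J'^2.$$
Together with \eqref{eq:few}, this yields
\begin{equation}\label{eq:corank}
\rho\le2^{-n-1}\nu'J'=2^{-n-1}J_0'\cdots J_{n-1}'\dim U'.
\end{equation}

Order the indices $\br$ lexicographically. Let $\mathcal C\subset U'\otimes\K(\bT)$ be spanned by the leading coefficients of the relations for $(\Omega',U',\lceil\bJ'/2\rceil)$, and choose relations whose leading coefficients form a basis of $\mathcal C$. Applying $\partial^{\mathbf s}$ to a relation shifts its leading index by $\mathbf s$ and preserves its leading coefficient. Taking all $\mathbf s\le\lfloor\bJ'/2\rfloor$ thus gives at least $2^{-n}J_0'\cdots J'_{n-1}\dim\mathcal C$ independent relations for $(\Omega',U',\bJ')$. By \eqref{eq:corank}, $\dim\mathcal C\le\frac12\dim U'$. Some subset of a basis of $U'$ spans a complement of $\mathcal C$, and its $\K$-span is the required $U''$.
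\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Start with Lemma~\ref{lem:base}. For each $i$ in turn, apply Lemma~\ref{lem:step} until the value $J_i'=\lfloor c_1p\rfloor$ has occurred. This takes at most $\lceil2/\varepsilon\rceil+1$ applications for each $i$, so at most $l_0$ factors are used. The hypothesis $J_i\ge32ne$ persists, since each entry is halved at most $l_0$ times. We end with a free triple in which $J_i\gg p$ for all $i$ and $\dim U\gg e^{-n}\dim E_\Omega$. For $c\in U$, each function $c\,\partial^\br f$ lies in $(H_\Omega E_\Omega)\otimes\K(\bT)$. Hence $\dim(H_\Omega E_\Omega)\ge J_0\cdots J_{n-1}\dim U$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec5}

After a dilation, we may assume that the common value of $\chi(a-b)$ is $1$. Choose disjoint sets $A'\subset A$ and $B'\subset B$ with $|A'|=N$ and $|B'|=3N$. With the exponents of Lemma~\ref{lem:digits},
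\begin{equation}\label{eq:one}
\prod_{i=0}^{n-1}(a_i-u_i)^{t_i}=1\qquad(a\in A',\ u\in B').
\end{equation}
Apply Proposition~\ref{prop:interp} to $A'$, with $M=nl_0p$ and $J=\lceil\sigma/k^2\rceil$. We shall rule out alternative (b), and then obtain a Baer subline from alternative (a).

\begin{lem}\label{lem:notb}
Alternative \textup{(b)} does not hold.
\end{lem}

\begin{proof}
Suppose that it holds, and let $S=\{i:J_i>p/(40n)\}$. Define
$$m_i=t_i-p\,\mathbf 1_S(i)+\mathbf 1_S(i-1),\qquad\theta_i=\begin{cases}t_i&\text{if }i\in S,\\m_i+J_i&\text{if }i\notin S.\end{cases}$$
Since $x_i^p=x_{i+1}$ on $\F_Q$, equation \eqref{eq:one} remains true with $m_i$ in place of $t_i$. The $\theta_i$ lie in the range required in Section~\ref{sec4}. Let $e$ and $\Omega$ be supplied by that section for the set $B'$, and note that $e\le J_i$ for every $i$. In the notation of \eqref{eq:f}, put
$$\Psi_{i,r}(Y)=h_i(Y)^{-m_i}\,\partial^{[r]}\big(h_i(Y)^{\theta_i}\big)\qquad(0\le r<J_i).$$
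This is a polynomial in $Y$ of degree $O(J_i)$ with coefficients in $\K^\Omega$. For $i\notin S$ this follows from $\theta_i-r\ge m_i$, and for $i\in S$ it follows from $-p\le m_i\le0$. If $a\in A'$, then $\prod_ih_i(a_i)^{m_i}=1$, so
$$\partial^{[\br]}f(a,\cdot)=\prod_i\Psi_{i,r_i}(a_i).$$
If a linear functional on $\K^\Omega$ kills all these functions, then by (b) it kills $f(\bT,\cdot)$, which has degree at most $M$. Thus these functions span $H_\Omega$.

Let $\Pi_i$ be the space of polynomials of degree at most $2e$ in each of $u_i^{(1)},\ldots,u_i^{(l)}$. We claim that all the values $\Psi_{i,r}(y)$, with $r<J_i$ and $y\in\K$, lie in $X_i\Pi_i$ for one space $X_i\subset\K^\Omega$ of dimension $O((J_i/e)^2)$.

We drop the subscript $i$ from $h,\theta,m$. By Hermite interpolation, each value is a linear combination of the derivatives $\partial^{[s]}\Psi_{i,r}(y)$ with $s<e$, where $y$ runs over a fixed set of $O(J_i/e)$ points of $\K\setminus\F_Q$. Fix one such $y$. Let $\mathcal P_s$ be the space of polynomials of degree at most $s$ in each $w_j=1/(y-u_i^{(j)})$, and write
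$$\eta(z)=\prod_{j=1}^l(1+w_jz)=\sum_s\eta_sz^s,\qquad\eta(z)^\theta=\sum_rg_rz^r.$$
The Leibniz rule gives
\begin{equation}\label{eq:leibniz}
\partial^{[s]}\Psi_{i,r}(y)\in h(y)^{\theta-m}\sum_{r'<J_i+e}g_{r'}\mathcal P_e.
\end{equation}
Comparing coefficients in $\eta\cdot(\eta^\theta)'=\theta\eta'\eta^\theta$, we obtain the $l$-variable form of the recurrence in \cite[Section~3.2]{C26}:
$$rg_r=\sum_{s=1}^l(\theta s+s-r)\,\eta_s\,g_{r-s},\qquad\eta_s\in\mathcal P_1,$$
where $g_r=0$ for $r<0$. Mark the indices in $(\rho-l,\rho]$ for every $\rho\ge0$ divisible by $e$ or by $p$. Only $O(J_i/e)$ indices below $J_i+e$ are marked. Every other index is reached from the preceding marked block by fewer than $e$ applications of the recurrence, none of which divides by a multiple of $p$. Hence the sum in \eqref{eq:leibniz} may be restricted to marked $r'$, at the cost of replacing $\mathcal P_e$ by $\mathcal P_{2e}=h(y)^{-2e}\Pi_i$. The functions $h(y)^{\theta-m-2e}g_{r'}$, for the chosen $y$ and the marked $r'$, span the required $X_i$.

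Now $\Pi_0\cdots\Pi_{n-1}E_\Omega\subset E_\Omega^+$, and so $H_\Omega E_\Omega\subset X_0\cdots X_{n-1}E_\Omega^+$. Proposition~\ref{prop:lower} and \eqref{eq:doubling} give
$$\Big(\frac pe\Big)^n\ll\prod_{i=0}^{n-1}\Big(\frac{J_i}e\Big)^2\ll\frac{(p\log p)^{2n}}{N^2e^{2n}}.$$
Since $e^n\ge(\sigma/k^3)^n\gg NQ^{-3\varepsilon/2}$, it follows that $N^3\ll Q^{1+3\varepsilon/2}(\log p)^{2n}$. This contradicts \eqref{eq:par}.
\end{proof}

\begin{lem}\label{lem:subline}
The degree $n$ is even, and some Baer subline contains at least $N$ points of $B'$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the curve in alternative (a). Its images under powers of $\phi$ have the same property, so we may assume that $dx_0\ne0$ on $\Gamma$. Put $K=\K(\Gamma)$, write $\tau_0,\ldots,\tau_{n-1}\in K$ for the coordinate functions, and let $\partial$ be the derivation of $K/\K$ with $\partial\tau_0=1$. For $1\le i<n$, let $C_i$ be the irreducible plane curve with generic point $(\tau_0,\tau_i)$, and put
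$$B^{(i)}=\{u\in B':(u_0,u_i)\in C_i\}.$$
Call $i\ne n/2$ \emph{special} if both coordinates are nonconstant of degree at most $2n$ on $C_i$. Call $i=n/2$ special if both have degree $1$. We claim that fewer than $N$ points of $B'$ lie outside the sets $B^{(i)}$ with $i$ special.

Otherwise these points have a rich curve $\Gamma'$. Put $D=D(\Gamma')$, and let $B''$ consist of those of the points that lie on $\Gamma'$, so that $|B''|\ge\sigma D$. Let $\Pi$ be the space of polynomials of degree at most $J$ in each coordinate, and put $F(\bT,u)=\prod_i(T_i-u_i)^{t_i+J}$. By \eqref{eq:one}, the derivatives of $F$ of order less than $J$ at points of $A'$ belong to $\Pi|_{B''}$. Applying (a) to the functionals that kill $\Pi|_{B''}$, we find $R\in K\otimes\Pi$ with
$$R(u)=\prod_i(\tau_i-u_i)^{t_i+J}\qquad(u\in B'').$$
These values are nonzero, since $\Gamma$ meets $A'$ and $A'\cap B'=\emptyset$. Extend $\partial$ to $K(\Gamma')$ by letting it kill $\K(\Gamma')$. Then
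\begin{equation}\label{eq:log}
\frac{\partial R}R=\sum_i\frac{(t_i+J)\,\partial\tau_i}{\tau_i-x_i}
\end{equation}
holds at every point of $B''$. After clearing denominators, the difference of the two sides has polar degree at most $n(J+1)D<|B''|$. So \eqref{eq:log} is an identity in $K(\Gamma')$.

Consider the zero divisor of $\tau_0-x_0$ on the smooth model of $\Gamma'$ over $K$. It has degree $D$, and it is reduced because $\partial(\tau_0-x_0)=1$. Its points lie over the generic point of $\Gamma'$, since $\tau_0$ is transcendental over $\K$. If no other $\tau_i-x_i$ vanishes at such a point, then \eqref{eq:log} shows that the order of $R$ there is congruent to $t_0+J$ modulo $p$. This order is nonnegative, so it is at least $t_0+J\ge p/(5n)$. As $R$ has at most $nJD$ zeros, these points have total degree at most $5n^2JD/p<D/(2n)$.

If $\tau_i-x_i$ also vanishes at one of the points, then $(x_0,x_i)$ maps $\Gamma'$ dominantly to $C_i$. In that case $B''\subset B^{(i)}$, so $i$ is not special. All such points lie in the fiber above $(\tau_0,\tau_i)$, whose degree is $[\K(\Gamma'):\K(C_i)]$. Both coordinates are nonconstant of degree at most $D$ on $\Gamma'$. The degree of the fiber is therefore at most $D/(2n)$ if $i\ne n/2$, and at most $D/2$ if $i=n/2$. Adding all the contributions gives less than $D$, a contradiction. This proves the claim.

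Next let $i\ne n/2$ be special, and put $g=\gcd(i,n)\le n/3$. The conjugates $y_j=u^{p^{ij}}$, for $0\le j<n/g$, are independent linear forms in the coordinates of $u$ over $\F_{p^g}$. If $u\in B^{(i)}$, then each pair $(y_j,y_{j+1})$ lies on a fixed conjugate of $C_i$. These conditions define an algebraic set of bounded degree and of dimension at most one, since $y_j$ determines $y_{j+1}$ up to finitely many choices. Hence $|B^{(i)}|\ll p^g\le Q^{1/3}$.

As $|B'|=3N$, we conclude that $n$ is even, that $n/2$ is special, and that $|B^{(n/2)}|\ge N$. With $q=\sqrt Q$, the points of $B^{(n/2)}$ satisfy $u^q=\gamma(u)$ for a M\"obius transformation $\gamma$. Move three of them to $0,1,\infty$ by an element of $\mathrm{PGL}_2(\F_Q)$. The equation keeps its form, and the new transformation fixes three points. The equation thus becomes $u^q=u$.
\end{proof}

To finish, we use the following case of Weil's bound \cite[Theorem~3.2]{MY}. Let $v_1,\ldots,v_s\in\F_{q^2}$ be distinct and pairwise nonconjugate over $\F_q$. Let $\psi_1,\ldots,\psi_s$ be characters of $\F_{q^2}$, with some $\psi_j$ nontrivial on $\F_q(v_j)^*$. Then
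\begin{equation}\label{eq:weil}
\Big|\sum_{x\in\F_q}\prod_{j=1}^s\psi_j(x-v_j)\Big|\le2s\sqrt q.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda$ be the subline in Lemma~\ref{lem:subline}, and let $\gamma\in\mathrm{PGL}_2(\F_Q)$ map it to $\PP^1(\F_q)$. The set $X=\gamma(B)\cap\F_q$ has at least $N-1\gg q^{2/3}$ elements. By the invariance of cross-ratios, $\chi((x-v)/(x-v'))$ is constant on $X\setminus\{v,v'\}$ for any two finite points $v,v'\in\gamma(A)$.

Put $s=\lceil\log_2q\rceil$. If $|A\setminus\Lambda|>2s$, then $\gamma(A)\setminus\PP^1(\F_q)$ contains pairwise nonconjugate points $v_0,\ldots,v_s$. Detecting the $s$ values $\chi((x-v_j)/(x-v_0))$ by orthogonality and applying \eqref{eq:weil}, we obtain
$$|X|\le q/2^s+O(s\sqrt q),$$
which is false. Thus $|A\setminus\Lambda|\le2s$. Now $|A\cap\Lambda|\ge N$, and the same argument gives $|B\setminus\Lambda|\le2s$. Finally, if $\chi$ were nontrivial on $\F_q^*$, we would reach the same contradiction by using its restriction to $\F_q$ and choosing $v_0,\ldots,v_s$ in $\gamma(A)\cap\F_q$. Hence $\chi$ is trivial on $\F_q^*$, which means that $d\mid(q+1)$.
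\end{proof}

\section{Sizes of maximal cliques in generalized Paley graphs}\label{sec6}

Let $\chi$ be a character of $\F_{q^2}$ of order $d$, and let $v_1,\ldots,v_s\in\F_{q^2}\setminus\F_q$ be distinct and pairwise nonconjugate. By orthogonality and \eqref{eq:weil}, the number of $x\in\F_q$ for which each $\chi(x-v_j)$ is a prescribed $d$-th root of unity is
\begin{equation}\label{eq:count}
q/d^s+O(s\sqrt q),
\end{equation}
with an absolute implied constant.

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Let $\chi$ have order $d$, so that it is trivial on $\F_q^*$. By Theorem~\ref{thm:main}, there is a Baer subline $\Lambda$ with $|C\setminus\Lambda|=O(\log q)$. Parametrize it by $g(x)=(\alpha x+\beta)/(\gamma x+\delta)$, $x\in\PP^1(\F_q)$, taking $\gamma=0$ if $\infty\in\Lambda$. Let $V$ consist of $g^{-1}(C\setminus\Lambda)$, together with $-\delta/\gamma$ if $\gamma\ne0$. Then $V\subset\F_{q^2}\setminus\F_q$. Put $X=\{x\in\F_q:g(x)\in C\}$. We use the identity
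\begin{equation}\label{eq:mobius}
g(x)-g(y)=\frac{(\alpha\delta-\beta\gamma)(x-y)}{(\gamma x+\delta)(\gamma y+\delta)}.
\end{equation}
Since $|X|\ge3$, it shows first that $\chi(\gamma x+\delta)$ is constant on $X$, and then that $\chi(x-v)$ is constant on $X$ for every $v\in V$.

Conversely, suppose that $x\in\F_q$ gives these same values for every $v\in V$. Then $g(x)$ is adjacent to every other point of $C$, by \eqref{eq:mobius} and its analogue for $y=\infty$. Maximality gives $x\in X$. So $X$ is exactly the set defined by these conditions. Conjugate elements of $V$ impose the same condition, because $X$ is nonempty and $\chi(x-v^q)=\chi(x-v)^q$. The result follows from \eqref{eq:count}, with $s$ the number of conjugacy classes that meet $V$.
\end{proof}

For the counterexample, we run the construction of \cite[Remark~6.2]{MY} with a growing number of points outside the subfield.

\begin{proof}[Proof of Proposition~\ref{prop:false}]
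Fix $\rho>0$. By the prime number theorem in arithmetic progressions, we can choose primes $p\equiv2\pmod3$ with $p/3^s\to\rho$ as $s\to\infty$. Put $q=p^2$ and $r=p^3$. Then $q\equiv1\pmod3$ and $GP(q^3,3)=GP(r^2,3)$. Since $3\mid(r+1)$, the subfield $\F_r$ is a clique.

By \cite[Lemma~1.1]{MY}, any set of at most $s$ vertices has at least $r^2/3^s-sr>r+2s$ common neighbors. We can therefore choose greedily a clique $\{v_1,\ldots,v_s\}$ of pairwise nonconjugate points outside $\F_r$. Let $X$ be its set of common neighbors in $\F_r$. By \eqref{eq:count},
$$|X|=r/3^s+O(s\sqrt r)=(\rho+o(1))q.$$
The same estimate shows that a vertex outside $\F_r$ which is not equal or conjugate to any $v_j$ has only $(\frac13+o(1))|X|$ neighbors in $X$. A maximal clique containing $X\cup\{v_1,\ldots,v_s\}$ therefore has $|X|+O(s)=(\rho+o(1))q$ elements.
\end{proof}

\section{Remarks and open questions}\label{sec7}

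\begin{rem}
We have not proved that $\omega(GP(p^3,3))=p$, and the conjecture of Martin and Yip remains open for $d\ge3$ when $q$ is restricted to primes. For $d=3$, cliques of size comparable to $p$ lie exactly at the threshold of Lemma~\ref{lem:notb}. For $d\ge4$, one would have to pass below the exponent $1/3$. The case $A=B=\F_p\subset\F_{p^3}$ shows that an argument doing so must distinguish fields with a subfield of index three from the others.
\end{rem}

\begin{rem}
The degree $n$ is fixed throughout. Section~\ref{sec4} differentiates fewer than $p$ times in each variable, and \eqref{eq:log} determines orders of vanishing only modulo $p$, so the proof does not apply in fixed characteristic. It also needs $\chi$ to be constant on the nonzero differences. It would be very interesting to obtain cancellation in $\sum_{a\in A,\,b\in B}\chi(a-b)$ in the range of Theorem~\ref{thm:main} when $Q$ is not a square.
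\end{rem}

\end{document}
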